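\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{qu}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\KS}{\mathsf{KS}}
\newcommand{\SKS}{\mathsf{SKS}}
\newcommand{\aKS}{\mathsf{KS}^+}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\val}[1]{\llbracket #1\rrbracket}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ps}{\mathbin{:}}
\newcommand{\len}{\operatorname{len}}
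\newcommand{\rl}[3]{{\scriptstyle #1}\,\dfrac{#2}{#3}}

\begin{document}

\title[Hardness of Random Formulae for Deep Inference]{On the Hardness of Random Formulae\\ for Deep Inference via Parallel Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that random CNF formulae are hard for $\KS$, the standard propositional deep inference system with neither cut nor cocontraction. With high probability, a random formula with $n$ variables and $2^kn$ clauses of width $k=\lfloor\frac17\log_2 n\rfloor$ is unsatisfiable and needs $\KS$ refutations of size $n^{\Omega(\log n)}$. Superpolynomial size is needed whenever the number of clauses is polynomial and the width tends to infinity. To bound the size of proofs we read formulae as series-parallel networks whose resistances are positive definite matrices, and give a condition on triples of literals under which this reading is sound. We meet the condition with tensor products of almost commuting matrices, built from the expansion of the formula.
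\end{abstract}

\maketitle

\section{Introduction}

In deep inference a rule may be applied to any subformula, and this allows all the structural rules of classical logic to be confined to atoms \cite{BT01}. The resulting system $\SKS$ is polynomially equivalent to Frege systems \cite{BG09}. Removing cut leaves a system, $\aKS$, that still simulates Frege systems quasipolynomially \cite{Jer09,BGGP16}. Removing also cocontraction and coweakening leaves $\KS$, which is complete, but whose strength is much less well understood.

The results on $\KS$ in the literature are upper bounds. It polynomially simulates truth tables and several versions of Resolution, and it has polynomial-size proofs of the functional and onto pigeonhole principles \cite{Das15} and quasipolynomial-size proofs of the unrestricted one \cite{Das14}. Moreover it becomes as strong as Frege systems as soon as the tautological clauses $x\vee\bar x$ are added to the formula being refuted (Prop.~\ref{prop:frege}). Das ends \cite{Das15} by observing that no technique was available for lower bounds in deep inference, and that even the case of $\KS$ might be as difficult as that of Frege systems. Lower bounds are known for sequent calculi without contraction, by monotone interpolation \cite{AJ26}, but these concern different systems.

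\emph{Random CNF formulae} are the usual test of whether a proof system is weak on typical inputs, rather than on inputs designed against it. They are known to be hard for Resolution \cite{CS88} and for sum-of-squares \cite{Gri01,Sch08}. With clauses of logarithmic width they are hard for cutting planes \cite{FPPR22,HP17} and for depth-two Frege systems with modular gates \cite{Con26}. Such results cannot be carried over to $\KS$ by simulation, since a system that simulates $\KS$ and gains nothing from tautological clauses also simulates Frege systems.

In this paper we prove that random formulae are hard for $\KS$. For a random $k$-CNF with $n$ variables and $m$ clauses, the following hold with high probability.
\begin{enumerate}
\item If $k=\Theta(\log n)$ and $m\le n^{8/7}$ then every $\KS$ refutation has size $n^{\Omega(\log n)}$ (Thm.~\ref{thm:log}).
\item If $m$ is bounded by a polynomial in $n$ then every $\KS$ refutation has size at least $n^{\Omega(\sqrt{k/\log k})-O(1)}$ (Thm.~\ref{thm:wide}). This is superpolynomial whenever $k$ tends to infinity.
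\end{enumerate}
Only the expansion of the formula is used, so the signs of the literals may even be chosen adversarially. The bounds are not exponential, and for constant $k$ they are only polynomial. They also do not separate $\KS$ from $\aKS$, because the hard formulae are not known to have short refutations in the latter.

In Sect.~\ref{sec:networks} we interpret literals by positive definite matrices, conjunction by addition and disjunction by the \emph{parallel sum} of Anderson and Duffin \cite{AD69}. The medial rule is then always sound, while the switch rule is not. Our main observation is that switch is sound for all formulae provided that $PQ^{-1}R$ has positive semidefinite symmetric part for all matrices $P,Q,R$ interpreting \emph{literals}. This is much weaker than commutativity, and it leaves room for interpretations in which an unsatisfiable formula looks true. A $\KS$ refutation must then be large in proportion to how true the formula looks.

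In Sect.~\ref{sec:tensor} we show that the condition holds for tensor products of almost commuting matrices. A single factor can separate true from false only by a small power of $n$, but the separations given by different factors multiply. In Sect.~\ref{sec:layers} we construct the factors. Here we combine two known ideas: the vector solutions for parity constraints of Grigoriev and Schoenebeck \cite{Gri01,Sch08}, applied to codes as in \cite{Tul09,Cha16}, and the gradual truncation by which Coudron and Vidick turn vector solutions into almost commuting matrices \cite{CV15} (see also \cite{Oza13}).

In Sect.~\ref{sec:bounds} we choose the codes so that, in each clause, some literal is true in many more factors than it is false. This gives the two results above, and also a lower bound on the length of atomic flows of $\aKS$ refutations.

\section{Deep inference and random formulae}\label{sec:prelim}

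In this section we fix the proof system and the distribution of formulae, and recall the one property of random formulae that we need.

\subsection{Deep inference}
We follow the presentation in \cite{Das15}. Formulae are built by $\wedge$ and $\vee$ from the units $\top,\bot$ and from literals, or \emph{atoms}, $x_i,\bar x_i$. We write $a$ for a literal, $\bar a$ for its dual and $\bar A$ for the De Morgan dual of a formula $A$.

\begin{defi}[Rules and systems]\label{dfn:rules}
The system $\KS$ has the following rules.
\[
\begin{array}{c@{\qquad\qquad}c@{\qquad\qquad}c}
\rl{\mathsf{ai}\downarrow}{\top}{a\vee\bar a} &
\rl{\mathsf{aw}\downarrow}{\bot}{a} &
\rl{\mathsf{ac}\downarrow}{a\vee a}{a}\\[2.2ex]
\textit{identity}&\textit{weakening}&\textit{contraction}
\end{array}
\]
\[
\begin{array}{c@{\qquad\qquad}c}
\rl{\mathsf{s}}{A\wedge(B\vee C)}{(A\wedge B)\vee C} &
\rl{\mathsf{m}}{(A\wedge B)\vee(C\wedge D)}{(A\vee C)\wedge(B\vee D)}\\[2.4ex]
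\textit{switch}&\textit{medial}
\end{array}
\]
It also has the rule $=$, which is the congruence generated by commutativity and associativity of both connectives and by the equations $A\vee\bot=A$, $A\wedge\top=A$, $\top\vee\top=\top$ and $\bot\wedge\bot=\bot$. The system $\aKS$ additionally has \emph{cocontraction}, from $a$ to $a\wedge a$, and \emph{coweakening}, from $a$ to $\top$.
\end{defi}

\begin{defi}[Derivations and size]\label{dfn:der}
\emph{Derivations} are generated as follows.
\begin{enumerate}
\item A formula $A$ is a derivation from $A$ to $A$.
\item If $\Phi_i$ is a derivation from $A_i$ to $B_i$, for $i=1,2$, and $\star\in\{\wedge,\vee\}$, then $\Phi_1\star\Phi_2$ is a derivation from $A_1\star A_2$ to $B_1\star B_2$.
\item If $\Phi_1$ is a derivation from $A$ to $B$, $\Phi_2$ is a derivation from $C$ to $D$, and $C$ follows from $B$ by an instance of a rule, then their vertical composition is a derivation from $A$ to $D$.
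\end{enumerate}
A \emph{proof} of $B$ is a derivation from $\top$ to $B$, and a \emph{refutation} of a CNF $F$ is a proof of the DNF $\bar F$. The \emph{size} $|\Phi|$ of a derivation is its number of atom occurrences.
\end{defi}

The next result is not used in our proofs, but it shows what any lower bound for $\KS$ has to avoid.

\begin{prop}\label{prop:frege}
A Frege refutation of a CNF $F$ over $x_1,\dots,x_n$ can be polynomially transformed into a $\KS$ refutation of $F\wedge\bigwedge_i(x_i\vee\bar x_i)$.
\end{prop}
\begin{proof}
See \cite{BG09,Jer09}, or \cite[Sect.~5]{Das15}.
\end{proof}

\subsection{Random formulae and expansion}
A \emph{$k$-CNF} is a conjunction of clauses $C_1,\dots,C_m$, each of which is a disjunction of $k$ literals on distinct variables. In a \emph{random} $k$-CNF the $m$ clauses are chosen independently and uniformly over the variables $x_1,\dots,x_n$. An event holds \emph{with high probability} if its probability tends to $1$ with $n$; the other parameters may depend on $n$.

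If $m\ge 2^kn$ then the expected number of satisfying assignments is $2^n(1-2^{-k})^m\le(2/e)^n$, so the formula is unsatisfiable with high probability.

\begin{defi}[Expansion]
The \emph{excess} of a set $J\subseteq\{1,\dots,m\}$ is $k|J|$ minus the number of distinct variables in the clauses $C_j$, $j\in J$. The formula is \emph{$(s,\beta)$-expanding} if every $J$ with $|J|\le s$ has excess at most $\beta|J|$.
\end{defi}

\begin{lem}\label{lem:expansion}
Let $k\le n/2$ and $\beta\ge1$, and suppose that $\varepsilon=m(6k^2s/n)^\beta$ is at most $1/2$. A random $k$-CNF is $(s,\beta)$-expanding with probability at least $1-2\varepsilon$.
\end{lem}
\begin{proof}
Fix $j\le s$ clauses and reveal their $kj$ variables one at a time. Whatever has been revealed so far, the next variable repeats an earlier one with probability at most $2kj/n$, and the excess is the number of repetitions. With $g=\lfloor\beta j\rfloor+1\ge j$, the probability of at least $g$ repetitions is at most
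\[
\binom{kj}{g}\Bigl(\frac{2kj}{n}\Bigr)^{g}\le\Bigl(\frac{6k^2s}{n}\Bigr)^{g}\le\Bigl(\frac{6k^2s}{n}\Bigr)^{\beta j}.
\]
There are at most $m^j$ choices for the clauses, and $\sum_{j\ge1}\varepsilon^j\le2\varepsilon$.
\end{proof}

\section{Formulae as networks of matrices}\label{sec:networks}

A formula can be drawn as an electrical network, with conjunctions in series and disjunctions in parallel, so that true formulae have low resistance. For scalar resistances this is a familiar device; see e.g.\ \cite{JK17}. In this section the resistances are matrices, and we find a condition under which $\KS$ remains sound.

Throughout, $V$ is a finite-dimensional real inner product space, $I$ is its identity and $\|\cdot\|$ is the Euclidean or the operator norm. Positive definite operators are understood to be symmetric, and we write $P[v]$ for $\ip{v}{Pv}$.

\subsection{Series and parallel sums}

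\begin{defi}[Resistances]
A \emph{resistance} is a positive definite operator on $V$, or the operator $0$, or the symbol $\infty$, where $\infty[0]=0$ and $\infty[v]=\infty$ for $v\ne0$. We write $P\le Q$ if $P[v]\le Q[v]$ for all $v$. The \emph{series sum} and \emph{parallel sum} are given by
\[
(P+Q)[v]=P[v]+Q[v],\qquad (P\ps Q)[v]=\min_{x+y=v}\bigl(P[x]+Q[y]\bigr).
\]
\end{defi}

If $P$ and $Q$ are positive definite then the minimum is attained where $Px=Qy$, and so $P\ps Q=(P^{-1}+Q^{-1})^{-1}$. In the other cases we have $P\ps0=0$ and $P\ps\infty=P$. Both operations are associative, commutative and monotone, and both commute with multiplication by positive scalars.

The series-parallel inequality of \cite{AD69} is precisely the soundness of medial.

\begin{prop}[Anderson and Duffin]\label{prop:medial}
$(P\ps P')+(Q\ps Q')\le(P+Q)\ps(P'+Q')$.
\end{prop}
\begin{proof}
For every decomposition $v=x+y$, the left hand side at $v$ is at most $P[x]+P'[y]+Q[x]+Q'[y]$.
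\end{proof}

The soundness of switch would be the inequality $(P+Q)\ps R\le P+(Q\ps R)$, which does not hold in general.

\begin{exa}
Take three distinct lines $p,q,r$ through the origin of the plane. Let $P[v]$ be the squared distance from $v$ to $p$ plus $\varepsilon\|v\|^2$, and define $Q$ and $R$ similarly. Fix $v\ne0$ on $p$ and let $\varepsilon\to0$. Then $(P+(Q\ps R))[v]$ tends to $0$, since $q$ and $r$ span the plane. However $((P+Q)\ps R)[v]$ stays bounded away from $0$, since $p$ and $q$ meet only at the origin and $v$ is not on $r$.
\end{exa}

\subsection{Compatible sets}
An operator $N$, not necessarily symmetric, is \emph{accretive} if $\ip{v}{Nv}\ge0$ for all $v$. Accretive operators form a convex cone. An invertible operator is accretive just if its inverse is, as can be seen by substituting $w=Nv$. (Cones with this property are studied in \cite{CL97}.)

\begin{defi}[Compatibility]
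A set $\cR$ of positive definite operators is \emph{compatible} if $PQ^{-1}R$ is accretive for all $P,Q,R\in\cR$. We write $\cR^*$ for the closure of $\cR$ under series sums, parallel sums and multiplication by positive scalars.
\end{defi}

The following lemma is the reason why we only ever need to examine literals, however complex the formulae in a proof may be.

\begin{lem}\label{lem:closure}
If $\cR$ is compatible then so is $\cR^*$.
\end{lem}
\begin{proof}
Call a triple $(P,Q,R)$ of positive definite operators \emph{good} if $PQ^{-1}R$ is accretive, or equivalently if $R^{-1}QP^{-1}$ is. The first of these products is linear in each of $P$, $Q^{-1}$ and $R$, and the second is linear in each of $P^{-1}$, $Q$ and $R^{-1}$.

Hence, if two entries of a triple are fixed, the operators that complete it to a good triple are closed under adding operators, under adding their inverses and under positive scalars. So we may enlarge the range of the first entry from $\cR$ to $\cR^*$, then that of the second, and finally that of the third.
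\end{proof}

\begin{lem}\label{lem:distrib}
If $\cR$ is compatible and $P,Q,R\in\cR^*\cup\{0,\infty\}$ then
\[
(P+Q)\ps(P+R)\le P+(Q\ps R).
\]
\end{lem}
\begin{proof}
If $P$ is $0$ or $\infty$ then the two sides are equal. If $Q=0$ then the inequality is $P\ps(P+R)\le P$, and if $Q=\infty$ then both sides are $P+R$; the same applies to $R$. So assume that $P,Q,R\in\cR^*$.

Given $v$, let $w=(Q\ps R)v$, $x=Q^{-1}w$ and $y=R^{-1}w$. Then $x+y=v$ and $Q[x]+R[y]=\ip{v}{w}=(Q\ps R)[v]$. Moreover
\[
P[v]-P[x]-P[y]=2\ip{x}{Py}=2\ip{w}{Q^{-1}PR^{-1}w}\ge0,
\]
because $Q^{-1}PR^{-1}$ is the inverse of $RP^{-1}Q$, which is accretive by Lemma~\ref{lem:closure}. Therefore $(P+Q)[x]+(P+R)[y]\le P[v]+(Q\ps R)[v]$, as required.
\end{proof}

\subsection{Interpreting derivations}
Contraction is still unsound, since it replaces $P\ps P=P/2$ by $P$. We compensate by recording, for each atom occurrence, how many atoms created by identity steps have been merged into it.

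\begin{defi}[Valuations and weights]
A \emph{valuation} assigns a positive definite operator $R_a$ to each literal $a$, in such a way that these operators together with $I$ form a compatible set. A \emph{weighting} of a formula assigns a natural number to each of its atom occurrences. The \emph{value} $\val{A}$ of a weighted formula is defined by
\[
\val{\top}=0,\qquad\val{\bot}=\infty,\qquad\val{A\wedge B}=\val A+\val B,\qquad\val{A\vee B}=\val A\ps\val B,
\]
where an occurrence of $a$ of weight $w$ has value $R_a/w$, read as $\infty$ if $w=0$.
\end{defi}

\begin{thm}\label{thm:sound}
Fix a valuation. Let $\Phi$ be a $\KS$ derivation from $A$ to $B$ whose identity steps have conclusions $a_1\vee\bar a_1,\dots,a_N\vee\bar a_N$, and let $E_\Phi=\sum_{i}(R_{a_i}\ps R_{\bar a_i})$. For every weighting of $A$ there is a weighting of $B$, of total weight greater by $2N$, such that
\[
\val{B}\le\val{A}+E_\Phi .
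\]
\end{thm}
\begin{proof}
All the resistances below lie in $\cR^*\cup\{0,\infty\}$, where $\cR$ is the compatible set of the valuation. We first consider a single instance of a rule.
\begin{enumerate}
\item For identity, give both new atoms weight $1$. The value changes from $0$ to $R_a\ps R_{\bar a}$.
\item For weakening, give the new atom weight $0$. The value remains $\infty$.
\item For contraction, add the two weights. The value is unchanged, as $(R_a/w)\ps(R_a/w')=R_a/(w+w')$.
\item For $=$, switch and medial, let each atom keep its weight. The equations preserve values, and medial does not increase them by Prop.~\ref{prop:medial}. For switch we have
\[
(P+Q)\ps R\le(P+Q)\ps(P+R)\le P+(Q\ps R)
\]
by monotonicity and Lemma~\ref{lem:distrib}.
\end{enumerate}
We now argue by induction on $\Phi$, following Dfn.~\ref{dfn:der}. For formulae, for composition by $\wedge$ and for vertical composition the claim is immediate from the inductive hypothesis and the cases above. If $\Phi$ is $\Phi_1\vee\Phi_2$ then $E_{\Phi_1},E_{\Phi_2}\le E_\Phi$, and so
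\[
\val{B_1}\ps\val{B_2}\le(E_\Phi+\val{A_1})\ps(E_\Phi+\val{A_2})\le E_\Phi+(\val{A_1}\ps\val{A_2}),
\]
again by Lemma~\ref{lem:distrib}.
\end{proof}

Notice that a cocontraction step would double a resistance, with no growth in the total weight to show for it. This is where the argument depends on working in $\KS$.

For a clause $C$ let $T_C=\sum_{a\in C}R_{\bar a}$, the resistance of the conjunction $\bar C$. The next result says, informally, that a refutation of size $M$ forces some $T_C$ to be not much greater than $M^2$.

\begin{cor}\label{cor:criterion}
Fix a valuation and a unit vector $v$ such that $(R_a\ps R_{\bar a})[v]\le1$ for all literals $a$. If a $k$-CNF with clauses $C_1,\dots,C_m$ has a $\KS$ refutation of size $M$ then
\[
\sum_{j=1}^m\bigl(I+M^{-2}T_{C_j}\bigr)^{-1}[v]\ge\frac12 .
\]
\end{cor}
\begin{proof}
Apply Thm.~\ref{thm:sound} to the refutation $\Phi$. It has at most $M/2$ identity steps, so $E_\Phi[v]\le M$ and every atom of its conclusion receives weight at most $M$. By monotonicity the conclusion has value at least $T/M$, where $T=T_{C_1}\ps\cdots\ps T_{C_m}$. Hence $T[v]\le M^2$.

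Let $G=(M^2I+T_{C_1})\ps\cdots\ps(M^2I+T_{C_m})$. Repeated use of Lemma~\ref{lem:distrib} gives $G\le M^2I+T$, so that $G[v]\le2M^2$. By the Cauchy--Schwarz inequality $G[v]\cdot G^{-1}[v]\ge1$, and therefore $M^2G^{-1}[v]\ge1/2$. The left hand side of this is the sum in the statement.
\end{proof}

\section{Valuations from almost commuting matrices}\label{sec:tensor}

Commuting operators are always compatible, but they are of no use against an unsatisfiable formula, since each common eigenvector behaves like an ordinary assignment. In this section we show that a limited amount of noncommutativity can be tolerated, and that it survives tensor products. We write $[X,Y]$ for $XY-YX$.

\subsection{Tensor products}
For $\lambda\ge1$ and a symmetric operator $X$ of norm at most $1$, define
\[
f_\lambda(X)=\frac{\lambda+\lambda^{-1}}2\,I-\frac{\lambda-\lambda^{-1}}2\,X .
\]
The eigenvalues of $f_\lambda(X)$ lie in $[\lambda^{-1},\lambda]$, and an eigenvalue $\xi\in\{\pm1\}$ of $X$ becomes $\lambda^{-\xi}$.

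\begin{lem}\label{lem:tensor}
Let $0<\eta<1/(2r)$ and $\lambda=(2r\eta)^{-1/8}$. For $p=1,\dots,r$ let $\cX_p$ be a set of symmetric operators of norm at most $1$ on a space $V_p$, any two of which have a commutator of norm at most $\eta$. Then $I$ and the operators
\[
f_\lambda(X^1)\otimes\cdots\otimes f_\lambda(X^r),\qquad X^p\in\cX_p,
\]
form a compatible set on $V_1\otimes\cdots\otimes V_r$.
\end{lem}
\begin{proof}
We first work in a single factor. Let each of $P,Q,R$ be either $I$ or $f_\lambda(X)$ for some $X\in\cX_p$, and write $N=PQ^{-1}R$ as $Y+Z$, with $Y$ symmetric and $Z$ antisymmetric. Any two of $P,Q,R$ have a commutator of norm at most $\lambda^2\eta/4$, and $[P,Q^{-1}]=Q^{-1}[Q,P]Q^{-1}$. From
\[
2Z=[P,Q^{-1}]R+Q^{-1}[P,R]-[R,Q^{-1}]P
\]
we obtain $\|Z\|\le\lambda^5\eta/2$. The singular values of $N$ are at least $\lambda^{-3}$, and $\lambda^8\eta\le1$, so the singular values of $Y$ are at least $\lambda^{-3}/2$.

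The same estimates apply if $\lambda$ is replaced by any number in $[1,\lambda]$, so $Y$ remains invertible as this parameter moves from $1$ to $\lambda$. At the start of this path $Y=I$, so $Y$ is positive definite by continuity, and thus $Y\ge(\lambda^{-3}/2)I$. Consequently
\[
N=Y^{1/2}(I+Z')Y^{1/2},\qquad\text{where}\quad\|Z'\|\le\lambda^8\eta=\frac1{2r}.
\]

For three members of the set in the statement, the product to be tested is a tensor product $N_1\otimes\cdots\otimes N_r$ of such operators. It therefore has the form $\hat Y^{1/2}\hat N\hat Y^{1/2}$, where $\hat Y=\bigotimes_pY_p$ is positive definite and $\hat N=\bigotimes_p(I+Z'_p)$. Expanding the last product gives $\|\hat N-I\|\le(1+\frac1{2r})^r-1<1$. So $\hat N$ is accretive, and then so is $\hat Y^{1/2}\hat N\hat Y^{1/2}$.
\end{proof}

\subsection{Layers}
We think of the eigenvalue $1$ as true and $-1$ as false. In the following definition the operators look like a random assignment when they are tested on one vector and one clause, although there need be no such assignment globally.

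\begin{defi}[Layers]\label{dfn:layer}
A \emph{layer} of \emph{defect} $\eta$ for a $k$-CNF $F$ consists of a space $V$, a unit vector $v\in V$ and symmetric operators $X_1,\dots,X_n$ of norm at most $1$ with the two properties below. For a literal $a$ we write $X_a$ for $X_i$ if $a$ is $x_i$, and for $-X_i$ if $a$ is $\bar x_i$.
\begin{enumerate}
\item $\|[X_i,X_{i'}]\|\le\eta$ for all $i,i'$.
\item For each clause $C=a_1\vee\dots\vee a_k$ of $F$ there is a decomposition $v=\sum_{\xi\in\{\pm1\}^k}v_\xi$ such that $X_{a_\ell}v_\xi=\xi_\ell v_\xi$ for all $\ell$ and $\xi$.
\end{enumerate}
The vectors $v_\xi$ are pairwise orthogonal, so $\mu_C(\xi)=\|v_\xi\|^2$ is a probability distribution, which we call the \emph{distribution of the layer at $C$}.
\end{defi}

\begin{defi}[Scores]
The \emph{score} of position $\ell$ for vectors $\xi^1,\dots,\xi^r\in\{\pm1\}^k$ is $\theta_\ell=\xi^1_\ell+\dots+\xi^r_\ell$. The vectors \emph{reach} $h$ if $\theta_\ell\ge h$ for some $\ell$.
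\end{defi}

\begin{thm}\label{thm:layers}
Let $F$ be a $k$-CNF with $m$ clauses, and take $r$ layers for $F$ of defect $\eta$, where $0<\eta<1/(2r)$. Suppose that, for each clause $C$, independent samples from the distributions of these layers at $C$ reach $h$ with probability at least $1-1/(4m)$. Then every $\KS$ refutation of $F$ has size at least
\[
\frac{(2r\eta)^{-h/16}}{2\sqrt m}.
\]
\end{thm}
\begin{proof}
We mark the data of the $p$th layer by a superscript $p$. Let $\lambda=(2r\eta)^{-1/8}$ and $v=v^1\otimes\cdots\otimes v^r$. Put $R_a=f_\lambda(X^1_a)\otimes\cdots\otimes f_\lambda(X^r_a)$ if the variable of $a$ occurs in $F$, and $R_a=I$ otherwise. This is a valuation by Lemma~\ref{lem:tensor}.

Fix a clause $C=a_1\vee\dots\vee a_k$. The vector $v$ is the orthogonal sum of the vectors $v^1_{\xi^1}\otimes\cdots\otimes v^r_{\xi^r}$, whose squared norms are the probabilities $\prod_p\mu^p_C(\xi^p)$. On such a vector $R_{a_\ell}$ acts as the scalar $\lambda^{-\theta_\ell}$ and $R_{\bar a_\ell}$ acts as $\lambda^{\theta_\ell}$. This has two consequences.

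First, $R_{a_\ell}\ps R_{\bar a_\ell}$ acts on it as $(\lambda^{\theta_\ell}+\lambda^{-\theta_\ell})^{-1}\le1/2$. For variables not in $F$ the parallel sum is $I/2$. So the hypothesis of Cor.~\ref{cor:criterion} holds.

Second, $T_C$ acts on it as $\sum_\ell\lambda^{\theta_\ell}$. So $(I+M^{-2}T_C)^{-1}$ acts as a scalar that is at most $1$, and is at most $M^2\lambda^{-h}$ if $\xi^1,\dots,\xi^r$ reach $h$.

If there is a refutation of size $M$ then Cor.~\ref{cor:criterion} now gives $1/2\le1/4+mM^2\lambda^{-h}$, that is, $M\ge\lambda^{h/2}/(2\sqrt m)$.
\end{proof}

\begin{rem}
The defect of our layers will be an inverse polynomial, so a single layer, for which $h=1$, gives no useful bound. We need a literal of high score in each clause. A tautological clause $x\vee\bar x$ has scores $\theta$ and $-\theta$, and if $x$ is unbiased in every layer then both are small with substantial probability. This is how the argument escapes Prop.~\ref{prop:frege}.
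\end{rem}

\section{Layers from expansion}\label{sec:layers}

We now show that an expanding formula has a layer whose distribution at every clause lives on a prescribed code. Vectors over $\FF_2$ are identified with sets, so that $+$ is symmetric difference, and we write $S+i$ for $S+\{i\}$.

\begin{defi}[Codes]
Given a subspace $W\subseteq\FF_2^k$ and a homomorphism $\sigma\colon W\to\{\pm1\}$, the \emph{code} that they define is
\[
\cC=\Bigl\{\xi\in\{\pm1\}^k:\ \prod_{\ell\in w}\xi_\ell=\sigma(w)\text{ for all }w\in W\Bigr\}.
\]
It has \emph{dual distance at least $\tau$} if $|w|\ge\tau$ for all nonzero $w\in W$.
\end{defi}

A code has $2^k/|W|$ elements. Multiplying all of them coordinatewise by a fixed vector of signs gives a code with the same $W$.

For the rest of this section we fix an $(s,\beta)$-expanding $k$-CNF $F$ and a code $\cC$ of dual distance at least $\tau$, where $2\beta<\tau\le k$. We put $\gamma=\tau-2\beta$.

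\begin{nota}
Let $U_j\subseteq\{1,\dots,n\}$ be the set of indices of the variables of $C_j$. Replacing positions in $C_j$ by these indices turns $W$ into a subspace $W_j$ of subsets of $U_j$. We transfer $\sigma$ to a homomorphism $\sigma_j$ on $W_j$, with a further factor $-1$ for each negated literal involved. Thus the values of the literals of $C_j$ under $\zeta\in\{\pm1\}^{U_j}$ form an element of $\cC$ just if $\prod_{i\in w}\zeta_i=\sigma_j(w)$ for all $w\in W_j$.

A \emph{combination} is a tuple $\bw=(w_1,\dots,w_m)$ with $w_j\in W_j$. We write $\|\bw\|$ for its number of nonzero entries, $\partial\bw=\sum_jw_j$ and $\sigma(\bw)=\prod_j\sigma_j(w_j)$.
\end{nota}

\begin{lem}\label{lem:comb}
Let $\bw$ be a combination.
\begin{enumerate}
\item\label{it:boundary} If $\|\bw\|\le s$ then $|\partial\bw|\ge\gamma\|\bw\|$.
\item\label{it:local} Suppose that $\tau=3$ and $\beta<6/5$. If $\|\bw\|\le s-1$ and $\partial\bw\subseteq U_j$ then $\partial\bw\in W_j$.
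\end{enumerate}
\end{lem}
\begin{proof}
Let $J$ be the set of indices of nonzero entries of $\bw$, and let $\delta_i$ be the number of entries containing $i$, so that $\sum_i\delta_i\ge\tau|J|$. Notice that a variable lying in $\delta\ge1$ of a set of clauses contributes $\delta-1$ to the excess of that set.

For (\ref{it:boundary}), every $i$ with $\delta_i=1$ is in $\partial\bw$, and so
\[
|\partial\bw|\ge\sum_{i:\,\delta_i\ge1}\bigl(\delta_i-2(\delta_i-1)\bigr)\ge\tau|J|-2\beta|J|.
\]

For (\ref{it:local}) we may assume that $w_j=0$, and it suffices to show that $J$ is empty. Consider the excess of $J\cup\{j\}$. If $\delta_i$ is odd then $i\in U_j$, so $i$ contributes at least $\delta_i\ge(\delta_i+1)/2$. If $\delta_i$ is even then $i$ contributes at least $\delta_i/2$. By expansion,
\[
\tfrac12\bigl(3|J|+|\partial\bw|\bigr)\le\beta(|J|+1).
\]
If $|J|=1$ then $|\partial\bw|\ge3$, which gives $3\le2\beta$. If $|J|\ge2$ then (\ref{it:boundary}) gives $(3-2\beta)|J|\le\beta$, and so $6\le5\beta$. Both contradict $\beta<6/5$.
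\end{proof}

\begin{prop}\label{prop:layer}
Let $d\ge k$ be an integer with $8d+4\le\gamma s$. Then $F$ has a layer of defect $4/d$ whose distribution at each clause is supported on $\cC$. If $\tau=3$ and $\beta<6/5$ then this distribution is uniform on $\cC$.
\end{prop}
\begin{proof}
Note that $s\ge8$, since $\gamma\le k\le d$.

\smallskip
\emph{The space.} Call a set $S\subseteq\{1,\dots,n\}$ \emph{small} if $|S|\le2d+1$. For small sets write $S\sim S'$ if $S+S'=\partial\bw$ for some $\bw$ with $\|\bw\|\le s/2$. There is at most one such $\bw$, by Lemma~\ref{lem:comb}(\ref{it:boundary}). If $S\sim S'$ by $\bw$ and $S'\sim S''$ by $\bw'$ then $\|\bw+\bw'\|\le s$ and $|\partial(\bw+\bw')|\le4d+2\le\gamma s/2$. The same lemma gives $\|\bw+\bw'\|\le s/2$, so $S\sim S''$ by $\bw+\bw'$. Thus $\sim$ is an equivalence relation.

Let $V$ have one orthonormal basis vector for each class. Choose a member $S_0$ of each class and, if $S_0\sim S$ by $\bw$, let $e_S$ be $\sigma(\bw)$ times the basis vector of that class. Then
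\begin{equation}\label{eq:gram}
\ip{e_S}{e_{S'}}=\begin{cases}\sigma(\bw)&\text{if $S\sim S'$ by $\bw$,}\\0&\text{if $S\not\sim S'$.}\end{cases}
\end{equation}
In particular this inner product depends only on $S+S'$. We put $v=e_\emptyset$.

\smallskip
\emph{The operators.} Let $\len(S)$ be the least size of a set in the class of $S$, and define
\[
\chi(S)=\min\bigl\{1,\ \max\{0,\ 2-\len(S)/d\}\bigr\}.
\]
So $\chi$ equals $1$ up to length $d$ and falls linearly to $0$ at length $2d$. If $S$ and $S'$ have at most $2d$ elements then $S\sim S'$ just if $S+i\sim S'+i$, and by the same combination. We may therefore define
\[
X_ie_S=\chi(S)\,\chi(S+i)\,e_{S+i}\qquad\text{for }|S|\le2d,
\]
and let $X_i$ vanish on the basis vectors of classes of length $2d+1$. Distinct basis vectors are sent to multiples of distinct basis vectors, with coefficients in $[-1,1]$, so $\|X_i\|\le1$.

For $|S|,|S'|\le2d$ we have $\ip{e_{S'}}{X_ie_S}=\chi(S)\chi(S')\ip{e_{S'}}{e_{S+i}}$, which is symmetric in $S$ and $S'$ by \eqref{eq:gram}. The basis vectors of classes of length $2d+1$ lie in the kernel of $X_i$ and are orthogonal to its image. Hence $X_i$ is symmetric.

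\smallskip
\emph{The defect.} If $|S|\le2d$ then $\len(S)$ and $\len(S+i)$ differ by at most $1$. Indeed, adding $i$ to a shortest member of the class of $S$ shows that $\len(S+i)\le\len(S)+1$. The reverse inequality follows in the same way if $\len(S+i)\le2d$, and is trivial otherwise.

All the operators vanish on classes of length at least $2d$. For $|S|\le2d-1$ we have
\[
[X_i,X_{i'}]\,e_S=\chi(S)\,\chi(S+i+i')\,\bigl(\chi(S+i')^2-\chi(S+i)^2\bigr)\,e_{S+i+i'}.
\]
Since $|\chi(S+i')-\chi(S+i)|\le2/d$, the coefficient has absolute value at most $4/d$. Again distinct classes are sent to distinct classes, so $\|[X_i,X_{i'}]\|\le4/d$.

\smallskip
\emph{The clauses.} For $S\subseteq U_j$ we have $\chi(S)=1$, as $k\le d$. So the $X_i$ with $i\in U_j$ preserve the span of these vectors $e_S$, on which they act as the commuting symmetric involutions $e_S\mapsto e_{S+i}$. This span contains $v$, so $v$ is a sum of common eigenvectors $v_\zeta$, for $\zeta\in\{\pm1\}^{U_j}$, as required in Dfn.~\ref{dfn:layer}. Their squared norms satisfy
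\[
\sum_\zeta\|v_\zeta\|^2\prod_{i\in S}\zeta_i=\ip{e_\emptyset}{e_S}\qquad\text{for all }S\subseteq U_j .
\]
If $S\in W_j$ then the right hand side is $\sigma_j(S)$ by \eqref{eq:gram}, so the distribution at $C_j$ is supported on $\cC$. If $\tau=3$ and $\beta<6/5$ then it is $0$ for all other $S$, by Lemma~\ref{lem:comb}(\ref{it:local}). The distribution then has the same Fourier coefficients as the uniform distribution on $\cC$, and so is equal to it.
\end{proof}

\section{Lower bounds for random formulae}\label{sec:bounds}

It remains to choose the codes. We do this in two ways. The first works for every width and makes a high score certain, while the second gives much higher scores but needs logarithmic width.

\subsection{Clauses of any width}

\begin{lem}\label{lem:shifts}
Let $2\le\tau\le k$ and $1\le r\le k/(11\tau\ln k)$. There are codes $\cC_1,\dots,\cC_r$ of dual distance at least $\tau$ such that every choice of $\xi^1\in\cC_1,\dots,\xi^r\in\cC_r$ reaches $\sqrt r/2$.
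\end{lem}
\begin{proof}
Let $W\subseteq\FF_2^k$ be maximal among the subspaces whose nonzero members all have at least $\tau$ elements. By maximality each coset of $W$ has a member with fewer than $\tau$ elements, so there are at most $k^\tau$ cosets. Hence the code $\cC$ defined by $W$ and $\sigma=1$ has at most $k^\tau$ elements. Let $\cC_p=z^p\cdot\cC$, where $z^1,\dots,z^r\in\{\pm1\}^k$ are independent and uniform.

Fix $c^1,\dots,c^r\in\cC$. The $k$ scores of the vectors $z^p\cdot c^p$ are independent, and each is a sum $\theta$ of $r$ independent uniform signs. Since $\mathbb E\,\theta^2=r$ and $\mathbb E\,\theta^4\le3r^2$, the Paley--Zygmund inequality gives $\Pr[\theta^2\ge r/4]\ge3/16$. By symmetry $\Pr[\theta\ge\sqrt r/2]\ge3/32$. The probability that some choice of $c^1,\dots,c^r$ fails to reach $\sqrt r/2$ is therefore at most $k^{\tau r}e^{-3k/32}\le e^{k/11-3k/32}<1$.
\end{proof}

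\begin{thm}\label{thm:wide}
There is a constant $c>0$ with the following property. Let $2\le k\le n^{1/8}$ and $m\le n^b$, where $b$ is a positive integer. With high probability, every $\KS$ refutation of a random $k$-CNF with $n$ variables and $m$ clauses has size at least
\[
n^{\,c\sqrt{k/(b\ln k)}\,-\,b}.
\]
\end{thm}
\begin{proof}
We take $c=1/1500$. Let $s=\lfloor\sqrt n\rfloor$, $\beta=5b$ and $\tau=10b+1$, so that $\gamma=1$. Since $m(6k^2s/n)^\beta\le(6^5n^{-1/4})^b$, the formula is $(s,\beta)$-expanding with high probability by Lemma~\ref{lem:expansion}.

Let $r=\lfloor k/(11\tau\ln k)\rfloor$. If $r=0$ then the exponent in the statement is negative and there is nothing to prove. Otherwise $\tau\le k$ and $r\ge k/(242\,b\ln k)$. Let $d=\lfloor\sqrt n/10\rfloor$. For large $n$, Prop.~\ref{prop:layer} applies to each of the codes of Lemma~\ref{lem:shifts} and gives $r$ layers of defect $\eta=4/d$. At each clause, samples from these layers reach $h=\sqrt r/2$ with probability $1$.

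As $r\le n^{1/8}$, we have $2r\eta\le n^{-1/3}$ for large $n$. By Thm.~\ref{thm:layers} a refutation has size at least $n^{h/48}/(2\sqrt m)\ge n^{\sqrt r/96-b}$, and $96\sqrt{242}<1500$.
\end{proof}

\begin{cor}
If $m$ is bounded by a polynomial in $n$ and $k$ tends to infinity then, with high probability, every $\KS$ refutation of a random $k$-CNF has size $n^{\omega(1)}$.
\end{cor}
\begin{proof}
For $k\le n^{1/8}$ this follows from Thm.~\ref{thm:wide}. For larger $k$ and large $n$ we have $m<2^k$, so the formula is satisfiable and has no refutation.
\end{proof}

\subsection{Clauses of logarithmic width}
With $r$ unbiased layers a typical score has magnitude about $\sqrt r$, so to reach $h=\Omega(k)$ we need about $k^2$ layers. This is far too many for the union bound above. Instead we use the Hadamard code, whose words all have coordinate sum at least $-1$. The scores then cannot be very negative on average, so they can all stay below $h$ only by being unusually close to $0$.

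\begin{lem}\label{lem:hadamard}
Let $K=2^t$, let $h\ge\sqrt K$ be an integer and let $r=Kh$. Choose $u_1,\dots,u_r\in\FF_2^t$ independently and uniformly, and put $\theta_\ell=\sum_p(-1)^{u_p\cdot\ell}$ for $\ell\in\FF_2^t$. Then
\[
\Pr\bigl[\theta_\ell<h\text{ for all }\ell\ne0\bigr]\le(324\,h/K)^{K/2}.
\]
\end{lem}
\begin{proof}
Let $\nu_u$ be the number of $p$ with $u_p=u$. Then $\theta=H\nu$, where $H$ is the $K\times K$ matrix with entries $(-1)^{u\cdot\ell}$. Recall that $H/\sqrt K$ is orthogonal. We call $\nu$ \emph{bad} if the event in the statement holds, and we count the bad vectors by comparing volumes.

We have $\theta_0=r$ and $\sum_\ell\theta_\ell=K\nu_0\ge0$, so $\sum_{\ell\ne0}\theta_\ell\ge-Kh$. If $\nu$ is bad then the positive terms of this sum total at most $Kh$, and therefore $\sum_{\ell\ne0}|\theta_\ell|\le3Kh$. For $z\in[-\frac12,\frac12)^K$ the vector $Hz$ has Euclidean norm at most $K/2$, and so $\ell_1$-norm at most $K^{3/2}/2\le Kh$. Thus, for bad $\nu$, the sets $H(\nu+[-\frac12,\frac12)^K)$ all lie in the region
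\[
\Bigl\{y:\ |y_0-r|\le K/2,\ \ \sum_{\ell\ne0}|y_\ell|\le4Kh\Bigr\}.
\]
This region has volume $K(8Kh)^{K-1}/(K-1)!\le K(8h)^{K-1}e^K$. The sets are disjoint and each has volume $K^{K/2}$, so there are at most $K(8h)^{K-1}e^KK^{-K/2}$ bad vectors.

The most likely value of $\nu$ has all entries equal to $h$. By Stirling's bounds its probability is
\[
\frac{r!}{(h!)^KK^r}\le e\sqrt r\,(2\pi h)^{-K/2}.
\]
Multiplying the two estimates, the probability that $\nu$ is bad is at most
\[
\frac{eK^{3/2}}{8\sqrt h}\Bigl(\frac{32e^2}{\pi}\cdot\frac hK\Bigr)^{K/2}\le2^K\Bigl(\frac{81h}{K}\Bigr)^{K/2}=\Bigl(\frac{324h}{K}\Bigr)^{K/2}.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:log}
Fix $\delta>0$, and let $k\ge\delta\log_2n$ and $m\le n^{8/7}$. With high probability, every $\KS$ refutation of a random $k$-CNF with $n$ variables and $m$ clauses has size $n^{\Omega(\log n)}$, where the implied constant depends only on $\delta$.
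\end{thm}
\begin{proof}
We may assume that $k\le2\log_2n$, since otherwise $m<2^k$ and the formula is satisfiable. Let $s=\lfloor n^{1/100}\rfloor$, $\beta=7/6$ and $\tau=3$, so that $\gamma=2/3$. Since $\frac{99}{100}\cdot\frac76>\frac87$, the formula is $(s,\beta)$-expanding with high probability by Lemma~\ref{lem:expansion}.

Let $K=2^t$ be the largest power of two not exceeding $k$, and label the first $K-1$ positions of a clause by the nonzero vectors $\ell\in\FF_2^t$. Let $W$ consist of the sets of labelled positions whose labels sum to $0$, and let $\sigma=1$. The resulting code $\cC$ has dual distance at least $3$. A uniform element of $\cC$ has entries $(-1)^{u\cdot\ell}$ in the labelled positions, for a uniform $u\in\FF_2^t$. For large $n$ we may apply Prop.~\ref{prop:layer} with $d=\lfloor s/15\rfloor$, and obtain a layer of defect $\eta=4/d$ whose distribution at every clause is uniform on $\cC$.

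Now let
\[
h=\Bigl\lfloor\frac{K}{324}\,(4m)^{-2/K}\Bigr\rfloor,\qquad r=Kh,
\]
and take $r$ copies of this layer. For large $n$ we have $4m\le n^2$, and $K>\frac\delta2\log_2n$, so $(4m)^{2/K}\le2^{8/\delta}$. Hence $h=\Omega(K)=\Omega(\log n)$, and in particular $h\ge\sqrt K$ for large $n$. By Lemma~\ref{lem:hadamard} the samples at each clause reach $h$ with probability at least $1-1/(4m)$.

Finally $r\le k^2=O(\log^2n)$, so $2r\eta\le n^{-1/200}$ for large $n$. By Thm.~\ref{thm:layers} a refutation has size at least $n^{h/3200}/(2\sqrt m)=n^{\Omega(\log n)}$.
\end{proof}

\begin{cor}\label{cor:main}
Let $k=\lfloor\frac17\log_2n\rfloor$ and $m=2^kn$. With high probability a random $k$-CNF with $n$ variables and $m$ clauses is unsatisfiable, and all its $\KS$ refutations have size $n^{\Omega(\log n)}$.
\end{cor}
\begin{proof}
We have $m\le n^{8/7}$, so Thm.~\ref{thm:log} applies. Unsatisfiability was noted in Sect.~\ref{sec:prelim}.
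\end{proof}

\subsection{Refutations with cocontraction}
The normalisation results for atomic flows turn our bounds into restrictions on $\aKS$ refutations. We refer to \cite[Sect.~3]{Das15} for the notions of the \emph{length} of a flow and of a \emph{contraction loop}.

\begin{thm}[Das]\label{thm:das}
A $\aKS$ proof of size $M$ whose flow has length $l$ can be transformed into a $\KS$ proof of the same conclusion of size $M^{O(l+1)}$. If the flow has no contraction loops then size $M^{O(1)}$ suffices.
\end{thm}
\begin{proof}
See \cite[Sect.~3]{Das15}.
\end{proof}

\begin{cor}
With high probability the following hold for the formulae of Cor.~\ref{cor:main}. Every $\aKS$ refutation without contraction loops has size $n^{\Omega(\log n)}$, and every $\aKS$ refutation of size $M$ whose flow has length $l$ satisfies $(l+1)\log M=\Omega(\log^2n)$.
\end{cor}
\begin{proof}
Combine Cor.~\ref{cor:main} with Thm.~\ref{thm:das}.
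\end{proof}

In particular the $\aKS$ refutations with flows of bounded length, and those without contraction loops, which between them account for all the upper bounds in \cite{Das15}, cannot refute these formulae in polynomial size.

\section{Conclusions}

We have shown that $\KS$ needs superpolynomial size to refute almost all CNFs of polynomial size and growing width, and size $n^{\Omega(\log n)}$ at suitable logarithmic widths. The argument places no restriction on the formulae occurring in a proof. This is because compatibility passes from literals to all formulae, which reduces a lower bound to the construction of one matrix for each literal.

By Prop.~\ref{prop:frege}, the same bounds for the formulae $F\wedge\bigwedge_i(x_i\vee\bar x_i)$ would be lower bounds for Frege systems. Equally, a polynomial simulation of Frege systems by $\KS$ would now imply that random formulae are hard for Frege systems, and a polynomial simulation of $\aKS$ would imply that they are hard for $\aKS$.

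Each unit of score gains only a polynomial factor in Thm.~\ref{thm:layers}, and our codes give scores of at most $O(k)$. It is not clear whether this limitation belongs to tensor products alone or to all valuations.

\begin{qu}
Do random $k$-CNFs require superpolynomial-size $\KS$ refutations for constant $k$? Do they require exponential size for $k=\Theta(\log n)$?
\end{qu}

Our layers rely on expansion, so they say nothing about formulae with short Resolution refutations or about the pigeonhole principle. We do not know whether $\KS$ polynomially simulates dag-like Resolution, or whether the quasipolynomial proofs of the unrestricted pigeonhole principle in \cite{Das14} can be made polynomial.

\end{document}
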